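\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,bbm,enumitem,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ch}{\mathfrak{c}}
\newcommand{\one}{\mathbbm{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{T(1) theorem for continuous entangled singular integral forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the $L^p$ boundedness of entangled multilinear forms with continuous, non-convolution Calder\'on--Zygmund kernels by T(1)-type conditions, and we dominate the bounded forms by sparse forms. The theorem applies to bipartite graphs and complete multipartite hypergraphs, for which only perfect dyadic versions were known. It also applies to all cycles, including the triangle, with kernels singular along any nondegenerate Lipschitz surface. In particular, the triangular Hilbert transform stays bounded when its singular plane is replaced by such a surface and the Hilbert kernel by the kernel of any Calder\'on--Zygmund operator.
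\end{abstract}

\maketitle

\section{Introduction}

A multilinear singular integral form is called entangled when its input functions share some of their variables. For translation invariant kernels, estimates of this kind go back to Kova\v{c} \cite{K12} and Durcik \cite{D15}, and they were extended to cubical structures of any dimension in \cite{DT20,DST22}. For general kernels one hopes for a criterion like the T(1) theorem of David and Journ\'e \cite{DJ84}. Kova\v{c} and Thiele \cite{KT13} found such a criterion for bipartite graphs, and Stip\v{c}i\'c \cite{S20} found one for multipartite hypergraphs with complete components. Both results concern perfect dyadic kernels. A continuous version, even for graphs, is posed as an open problem in \cite{S20}.

The smallest graph that is not bipartite, the triangle, leads to the triangular Hilbert transform. After partial results such as \cite{KTZ15,DKT19}, recent preprints of OpenAI \cite{O1,O2} bound this form and its dyadic model on $L^3\times L^3\times L^3$. The continuous result concerns the kernel $1/(x+y+z)$.

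In this paper we prove a continuous T(1) theorem that covers both situations. For the triangle, and for every longer cycle, the kernel may be singular along a surface that is merely Lipschitz.

\begin{definition}
Let $H=(V,E)$ be a finite $r$-uniform hypergraph without isolated vertices, and let $n=|V|>r$. A \emph{face} is a subset of an edge. Every other subset of $V$ is a \emph{non-face}. For $x\in\R^V$ and $U\subseteq V$ write $x_U=(x_v)_{v\in U}$ and $U^c=V\setminus U$. A set $\Gamma\subset\R^V$ is a \emph{singular surface} for $H$ if for every $e\in E$ there is a Lipschitz map $\gamma_e\colon\R^e\to\R^{e^c}$ such that
\[ \Gamma=\{x:x_{e^c}=\gamma_e(x_e)\}. \]
\end{definition}

We measure distances in the maximum norm and put $\rho(x)=\dist(x,\Gamma)$. Fix $0<\delta<1$. A \emph{Calder\'on--Zygmund kernel} is a function $K$ satisfying, off $\Gamma$,
\begin{equation}\label{CZ}
|K(x)|\le\rho(x)^{r-n},\qquad
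|K(x)-K(x')|\le\frac{|x-x'|^\delta}{\rho(x)^{n-r+\delta}}\quad\text{if }|x-x'|\le\tfrac12\rho(x).
\end{equation}
We make the qualitative assumption that $K$ is bounded and vanishes when $\rho$ is large. No constant will depend on this truncation. For bounded, compactly supported functions $F_e$ on $\R^e$ define
\[ \Lambda(\mathbf F)=\int_{\R^V}K(x)\prod_{e\in E}F_e(x_e)\,dx,
\qquad T_e(\one)(x_e)=\int_{\R^{e^c}}K(x)\,dx_{e^c}. \]

We allow two types of connected components. Each comes with a threshold $d_e$, which is the same for all edges of the component.
\begin{enumerate}[label=(\Roman*)]
\item The vertices of the component are divided into classes $V^{(1)},\dots,V^{(r)}$, of sizes $n_1,\dots,n_r$, and each edge has one vertex in each class. All minimal non-faces in the component have two elements, and $x_v=x_{v'}$ on $\Gamma$ whenever $v,v'$ are in the same class. We put
\[ d_e=\max_i\prod_{j\ne i}m_j, \]
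where $m_i=n_i$ if the component is complete and all $n_i\ge2$, and $m_i=n_i+1$ otherwise.
\item We have $r=2$ and the component is a cycle of length at least three. Nothing more is assumed about $\Gamma$, and $d_e=2$.
\end{enumerate}
When the singularity is diagonal, all bipartite graphs and all complete $r$-partite hypergraphs are of type (I).

For a cube $Q\subset\R^V$ we denote its side length by $\ell(Q)$, its projection to $\R^U$ by $Q_U$, and the average over it by $[\,\cdot\,]_Q$. Fix an edge $e_0$. A family $\mathcal S$ of dyadic cubes in $\R^{e_0}$ is \emph{sparse} if there are disjoint sets $E_S\subseteq S$ with $|E_S|\gtrsim|S|$. We let $S^*\subset\R^V$ be the cube of side $C_0\ell(S)$ centered at the point of $\Gamma$ above the center of $S$. Here $C_0$ is a large constant depending on $\Gamma$.

\begin{theorem}\label{main}
Suppose that every component of $H$ is of type \textup{(I)} or \textup{(II)} and that $\sum_e1/d_e>1$. The following statements are equivalent.
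\begin{enumerate}[label=\textup{(\alph*)}]
\item For all cubes $Q\subset\R^V$ and all $e\in E$,
\[ \Big|\int_QK\Big|\lesssim\ell(Q)^r,\qquad\|T_e(\one)\|_{\mathrm{BMO}(\R^e)}\lesssim1. \]
\item For all cubes $Q\subset\R^V$ and all $e\in E$,
\[ \int_{Q_e}\Big|\int_{Q_{e^c}}K\,dx_{e^c}\Big|\,dx_e\lesssim\ell(Q)^r. \]
\item For all exponents $d_e<p_e\le\infty$ with $\sum_e1/p_e=1$,
\[ |\Lambda(\mathbf F)|\lesssim\prod_e\|F_e\|_{p_e}. \]
\item The estimate in \textup{(c)} holds for one such choice of exponents.
\item For all $q_e>d_e$ and every $\mathbf F$ there is a sparse family $\mathcal S$ such that
\[ |\Lambda(\mathbf F)|\lesssim\sum_{S\in\mathcal S}|S|\prod_e[|F_e|^{q_e}]_{S^*_e}^{1/q_e}. \]
\end{enumerate}
The implicit constants depend only on $H$, $\delta$, the exponents, the Lipschitz constants of the maps $\gamma_e$, and on each other.
\end{theorem}

For complete components with at least two vertices in each class, the range in (c) is exactly that of \cite{S20}. The case of the triangle has the following consequence.

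\begin{corollary}\label{cor}
Let $\varphi\colon\R^2\to\R$ be bi-Lipschitz in each variable, uniformly in the other. Let $k(z,z')$ be a standard one-dimensional Calder\'on--Zygmund kernel, truncated as above, whose integral operator has norm at most $1$ on $L^2(\R)$. If $p_1,p_2,p_3>2$ and $\sum1/p_i=1$, then
\[ \Big|\int_{\R^3}F_1(x,y)F_2(y,z)F_3(z,x)\,k(z,\varphi(x,y))\,dx\,dy\,dz\Big|
\lesssim\prod_{i=1}^3\|F_i\|_{p_i}. \]
\end{corollary}

For example, the smooth truncations of $1/(z-\varphi(x,y))$ give uniformly bounded forms, and $\varphi=-x-y$ gives the triangular Hilbert transform. By \cite{CMM82}, $k$ may also be the Cauchy kernel of a Lipschitz curve.

Two features of the perfect dyadic model are lost in the continuous setting. First, the conditions $T_e(\one)=0$ no longer provide cancellation on individual cubes. We recover it by expanding the remaining variables at larger and larger scales, until the variables with cancellation form a non-face. Second, the cubes along $\Gamma$ do not form a martingale, so convex energies do not telescope exactly. We show that the error is controlled by energies of single functions and by a Carleson measure coming from the derivatives of $\gamma_e$.

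The telescoping method is due to Kova\v{c} \cite{K11,K12}. The idea of controlling a triangular form by the convexity of a trace power of a Gram operator is taken from \cite{O1,O2}, although we use no result of these preprints. Random dyadic grids are used as in \cite{NTV03,H12}.

The theorem has limits. It omits a few very sparse graphs for which $\sum1/d_e\le1$, and for components with a one-vertex class our thresholds may exceed those of \cite{S20}. It does not treat connected graphs that properly contain a triangle. Nor does it treat the higher simplex Hilbert transforms, whose boundedness remains open; see \cite{DFR26}.

Section \ref{sec2} fixes notation. Section \ref{sec3} contains the localized estimates. In Section \ref{sec4} we decompose the kernel, and in Section \ref{sec5} we prove Theorem \ref{main} and Corollary \ref{cor}.

\section{Notation and terminology}\label{sec2}

Write $P(x)=\prod_eF_e(x_e)$. Cubes are half-open and have sides parallel to the axes. For $Q=\prod_vI_v$, the symbol $[f]_Q^U$ denotes the average in the variables $x_U$ only. The function $h_v$ equals $1$ or $-1$ according to the half of $I_v$ that contains $x_v$. The cube with center $x$ and side $u$ is $Q(x,u)$.

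We often use Finner's inequality \cite{F92}: if each variable occurs in at most $d$ of the functions $f_j$, then
\begin{equation}\label{finner}
\Big[\prod_j|f_j|\Big]_Q\le\prod_j[|f_j|^d]_Q^{1/d}.
\end{equation}
The same holds on any product of probability spaces.

The map $\tau_{e,e'}$ that sends $x_e$ to $x_{e'}$, for $x\in\Gamma$, is bi-Lipschitz. Also, $\rho(x)\sim|x_{e^c}-\gamma_e(x_e)|$. We write $M$ for the Hardy--Littlewood maximal operator and $M_*$ for the composition of the one-dimensional maximal operators in all variables. The operator $M_*$ is bounded on $L^p(\ell^2)$ for $1<p<\infty$, and it dominates averages in any subset of the variables almost everywhere.

A cube $Q(x,u)\subset\R^V$ is \emph{admissible} if $u\in2^{\mathbb Z}$ and $\rho(x)\le u$. We define a measure on admissible cubes by
\[ \int f\,d\mu=\sum_{u\in2^{\mathbb Z}}u^{r-n}\int_{\rho(x)\le u}f(Q(x,u))\,dx. \]
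Given $Q$ and an integer $s\ge1$, divide each $I_v$ into $2^s$ equal \emph{cells}. Choose cells $a_v,a_v'\subset I_v$ independently and uniformly at random. For $Z\subseteq V$ define
\[ \square^ZP(a,a')=\sum_{Y\subseteq Z}(-1)^{|Y|}[P]_{a'_Y\times a_{Y^c}},
\qquad\osc_s^Z(Q)=\E|\square^ZP(a,a')|. \]

Each coordinate gets an independent random dyadic grid. Its intervals of generation $k$ are $2^{-k}[j,j+1)+\sum_{i>k}\omega_i2^{-i}$, with independent fair bits $\omega_i$. The lattice of each generation is uniformly distributed. Given the lattice of generation $l$, that of generation $k<l$ is uniformly distributed among its $2^{l-k}$ possible positions. We let $\mathsf E_k^U$ denote averaging over the intervals of generation $k$ in the variables $x_U$, and $\mathsf D_k^U=\prod_{v\in U}(\mathsf E_{k+1}^v-\mathsf E_k^v)$.

\section{Boundedness of localized forms}\label{sec3}

In this section $q_e\in(d_e,d_e+1]$ is constant on each component. We fix a cube $Q^*$ and bounded functions $F_e\ge0$ supported in $Q_e^*$, with $[F_e^{q_e}]_{Q_e^*}\le1$. Put $\widetilde F_e=(M_*F_e^{d_e})^{1/d_e}$. An admissible cube $Q\subseteq Q^*$ is \emph{good} if
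\[ [\widetilde F_e^{q_e}]_{Q'_e}\le C_1\quad\text{for all $e$ and all cubes }Q'\supseteq Q. \]
Implicit constants may depend on $C_1$.

\begin{proposition}\label{local}
For each $s\ge1$ there is a function $\D_s\ge0$ on admissible cubes such that
\begin{equation}\label{total}
\int\D_s\,d\mu\lesssim s^2\ell(Q^*)^r
\end{equation}
and the following estimates hold for every good cube $Q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $Z$ is a minimal non-face, then $\osc_s^Z(Q)\lesssim\D_s(Q)$.
\item If $v\in e$ and $\beta$ is a function of $x_{e\setminus v}$, then
\[ |[\beta h_vP]_Q|\lesssim[|\beta|^2w_Q]_Q^{1/2}\D_1(Q)^{1/2},\qquad
w_Q=\prod_{e'\in\mathcal L}\big([F_{e'}^{d_e}]_Q^{(e\setminus v)^c}\big)^{1/d_e}. \]
Here $\mathcal L$ is a list of edges from the component of $e$, possibly with repetitions, that depends only on $e$ and $v$. Each vertex of $e\setminus v$ occurs at most $d_e$ times in $\mathcal L$.
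\end{enumerate}
\end{proposition}

We prove this with $P$ replaced by the product over one component, together with
\begin{equation}\label{first}
\osc_s^{\{v\}}(Q)\lesssim\D_s(Q)^{1/2}.
\end{equation}
The proposition then follows by adding the functions $\D_s$ of the components. Indeed, all the expressions factor over components, and a component without cancellation contributes $O(1)$ by \eqref{finner}. A minimal non-face that meets two components is a pair, and then \eqref{first} applies twice. From now on we write $d,q$ for $d_e,q_e$, and
\[ \Pi_v=\prod_{e\ni v}F_e,\qquad G_v=[\Pi_v]_{a_v}-[\Pi_v]_{a_v'}, \]
where the averages are taken in $x_v$.

\begin{proof}[Proof of Proposition \ref{local} for type \textup{(I)}]
We combine the functions into one by attaching tags to the variables. For tags $v_i\in V^{(i)}\cup\{*\}$ let
\[ F((v_1,x_1),\dots,(v_r,x_r))=F_{\{v_1,\dots,v_r\}}(x_1,\dots,x_r) \]
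if the tags form an edge, and let $F=1$ otherwise. Given a box $R=\prod_iJ_i\subset\R^r$ and a function $c$ from the tags to $\{1,2\}$, put $\nu_i=\sum_vc(v)\delta_v\otimes\one_{J_i}dx/|J_i|$, where $v$ runs over $V^{(i)}\cup\{*\}$. Define
\[ N_c(R)=\int\prod_{j_1=1}^{m_1}\cdots\prod_{j_r=1}^{m_r}F(\xi_{1,j_1},\dots,\xi_{r,j_r})\prod_{i,j}d\nu_i(\xi_{i,j}),
\qquad\En(R)=\sum_cN_c(R)^{q/(m_1\cdots m_r)}. \]
By \eqref{finner}, $\En(R)\lesssim1+\sum_e[F_e^q]_R$. Integrating first in the variables of the first class, we can write each term of $\En(R)$ as
\begin{equation}\label{norm}
\|f\|_{L^m}^\kappa,\qquad m=m_1,\quad\kappa=\frac{q}{m_2\cdots m_r}\in(1,m].
\end{equation}
Here $f\ge1$ is a function of the remaining variables, and it depends linearly on $\nu_1$. The same holds in each class, so each term is separately convex in the measures $\nu_i$.

For $Q\subseteq Q^*$ set
\[ \D_s(Q)=\sum_e\big(\E_{R}\En(R)-\En(8Q_e)\big), \]
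where $R$ runs over the partition of the concentric dilate $8Q_e$ into cubes of side $2^{-s}\ell(Q)$. Set $\D_s(Q)=0$ for all other $Q$. Let $\En_0$ be the value of $\En$ when all $F_e$ vanish, and let $b(u)=\int_{\R^r}(\En(Q(x,u))-\En_0)\,dx$. Then $|b(u)|\lesssim\ell(Q^*)^r$ for $u\le8\ell(Q^*)$, and therefore
\[ \int\D_s\,d\mu\lesssim\sum_{u\le\ell(Q^*)}\big(b(2^{-s}u)-b(8u)\big)\lesssim s\,\ell(Q^*)^r. \]

Let $Q$ be good and let $v\in e\cap V^{(1)}$. The cube $8Q_e$ contains all the intervals $I_{v'}$, each in the coordinate of its class. Take $f$ as in \eqref{norm} for this cube, and let $g$ be the corresponding function when the first side is replaced by a random cell. Then $\E g=f$ and $\|f\|_m+\E\|g\|_m\lesssim1$. For $f_\tau=f+\tau(g-f)$, differentiation and the Cauchy--Schwarz inequality give
\[ \frac{d^2}{d\tau^2}\|f_\tau\|_m^\kappa\ge\kappa(\kappa-1)\|f_\tau\|_m^{\kappa-m}\int f_\tau^{m-2}(g-f)^2. \]
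For $0\le\tau\le(2+2\|g\|_m)^{-1}$ we have $f_\tau\ge f/2$ and $\|f_\tau\|_m\lesssim1$. Taylor's formula now gives
\[ \E\frac{\int f^{m-2}(g-f)^2}{1+\|g\|_m}\lesssim\E\|g\|_m^\kappa-\|f\|_m^\kappa\le\D_s(Q). \]
Hence $\E(\int f^{m-2}(g-f)^2)^{1/2}\lesssim\D_s(Q)^{1/2}$. Apply this to two choices of $c$ that differ only at $v$. Their weights $f$ are comparable, so the same bound holds for the part of $g-f$ that comes from the tag $v$.

Write $W_Z=\prod_{e\cap Z=\emptyset}F_e$. Suppose that $v\in Z$, that no other vertex of $Z$ shares an edge with $v$, and that $|V^{(1)}\setminus Z|\le m-2$. In each class $i\ge2$, restrict the integration so that each tag in $V^{(i)}\setminus Z$ occurs once and all other tags are $*$. Since $f$ dominates both $1$ and the contribution of each tag in $V^{(1)}\setminus Z$, we obtain
\begin{equation}\label{square}
\E[W_ZG_v^2]_Q^{1/2}\lesssim\D_s(Q)^{1/2}.
\end{equation}
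The same argument works for vertices in the other classes.

If $Z=\{v,v'\}$ is a non-face, then \eqref{square} applies to both vertices, by the choice of the numbers $m_i$. Since $\osc_s^Z(Q)\le\E[W_Z|G_v||G_{v'}|]_Q$, we get (i).

For (ii), take $Z=\{v\}$ if $m_1=n_1+1$. Otherwise take $Z=\{v,v'\}$ with another vertex $v'\in V^{(1)}$, and average in $x_{v'}$ first. The Cauchy--Schwarz inequality and \eqref{finner} give
\[ [|\beta|W_{\{v\}}|G_v|]_Q\le[|\beta|^2w_Q]_Q^{1/2}[W_ZG_v^2]_Q^{1/2}. \]
Here $\mathcal L$ consists of the edges that avoid $v$, and in the second case the edges through $v'$ are listed twice. Taking $s=1$ proves (ii), and taking $\beta=1$ proves \eqref{first}.
\end{proof}

For cycles we need some trace inequalities. Let $\kappa=q/2\in(1,3/2]$. For positive trace class operators put
\[ f(T)=\tr T^\kappa,\qquad\Delta(T_0,T_1)=\tfrac12f(T_0)+\tfrac12f(T_1)-f\big(\tfrac12T_0+\tfrac12T_1\big). \]
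Suppose that $A$ and $B$ are Hilbert--Schmidt operators into the same space and that $D$ is a self-adjoint unitary on that space. With the row operator $X=(A\ B)$, we write
\[ \Delta(A,B;D)=\Delta\big(X^*(1+D)X,X^*(1-D)X\big). \]
Schatten norms are denoted by $\|\cdot\|_{S^p}$.

\begin{lemma}\label{matrix}
For positive trace class operators we have
\begin{gather}
|f(S_0+T_0)-f(S_0+T_1)-f(S_1+T_0)+f(S_1+T_1)|\lesssim\Delta(S_0,S_1)+\Delta(T_0,T_1),\label{mixed}\\
|f(S+T_0)-f(S+T_1)|^2\lesssim\Delta(T_0,T_1)\big(f(S+T_0)+f(S+T_1)\big).\label{grad}
\end{gather}
If $A,B$ and $A_i\colon\mathcal H_{i+1}\to\mathcal H_i$, $i\in\mathbb Z/3\mathbb Z$, are Hilbert--Schmidt operators with operator norms $O(1)$, and $D_i$ is a self-adjoint unitary on $\mathcal H_i$, then
\begin{gather}
\|A^*DB\|_{S^2}^2\lesssim\Delta(A,B;D),\label{two}\\
|\tr(D_1A_1D_2A_2D_3A_3)|\lesssim\sum_i\Delta(A_{i-1}^*,A_i;D_i).\label{three}
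\end{gather}
\end{lemma}

\begin{proof}
By continuity we may work in finite dimensions. The Hessian of $f$ is the nonnegative quadratic form
\[ H_T(Y)=c_\kappa\int_0^\infty\tr\big((T+\lambda)^{-1}Y(T+\lambda)^{-1}Y\big)\lambda^{\kappa-1}\,d\lambda. \]
It is decreasing in $T$ and homogeneous of degree $\kappa-2$ in $T$. Along the segment $T_\tau=(1-\tau)T_0+\tau T_1$ we have $2\min(\tau,1-\tau)T_{1/2}\le T_\tau\le2T_{1/2}$. Since $\kappa-2>-1$, it follows that, with $Y=T_1-T_0$,
\[ \Delta(T_0,T_1)\sim H_{T_{1/2}}(Y)\sim\int_0^1H_{T_\tau}(Y)\,d\tau. \]
The expression on the left of \eqref{mixed} is a double integral of the bilinear Hessian at $S_\sigma+T_\tau$. The Cauchy--Schwarz inequality and monotonicity prove \eqref{mixed}. Pairing $Y$ with $T$ in the Hessian gives $|\tr(T^{\kappa-1}Y)|^2\lesssim f(T)H_T(Y)$. Integrating this along $T=S+T_\tau$ proves \eqref{grad}.

Next put $Y_\lambda=XX^*(XX^*+\lambda)^{-1}$ and $g(\lambda)=\tr(DY_\lambda DY_\lambda)$. Then $g$ is decreasing and
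\[ \Delta(A,B;D)\sim\int_0^\infty g(\lambda)\lambda^{\kappa-1}\,d\lambda. \]
Let $A_{\le t}$ be the part of the singular value decomposition of $A$ with singular values at most $t$. The function $x/(x+t^2)$ is operator monotone, so $A_{\le t}A_{\le t}^*\le2t^2Y_{t^2}$, and likewise for $B$. Consequently,
\begin{equation}\label{band}
\|A_{\le t'}^*DB_{\le t''}\|_{S^2}^2\le4t^4g(t^2)\qquad\text{for }t',t''\le t.
\end{equation}
Taking $t$ to be a large constant proves \eqref{two}.

To prove \eqref{three}, truncate all three operators at dyadic levels $t\lesssim1$ and telescope. In each resulting term, one operator, say $A_1$, is restricted to singular values in $(t/2,t]$, and the other two are truncated at $t$ or $t/2$. The restricted operator equals $(A_1)_{\le t}Y(A_1)_{\le t}$ for some $Y$ with $\|Y\|\le2/t$. By \eqref{band} at the first and second vertices, the term is $O(t^3g_1(t^2)^{1/2}g_2(t^2)^{1/2})$, where $g_i$ is the function $g$ at the $i$-th vertex. Summing over $t$ and using $2\kappa\le3$ gives \eqref{three}.
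\end{proof}

Let $v$ be a vertex of a cycle. Denote its variable by $x$, those of its neighbors by $y,z$, and the two adjacent functions by $A(x,y)$ and $B(x,z)$. Given probability measures for $x,y,z$, we regard $A$ and $B$ as integral operators into functions of $x$ and define
\[ \En_v=f(AA^*+BB^*)=f(X^*X). \]
The first expression shows convexity in the measures for $y$ and $z$. The second shows convexity in the measure for $x$. We write $\En_v(Q)$ for the value at the uniform measures on the sides of $Q$, so that
\begin{equation}\label{size}
\En_v(Q)\lesssim[A^2]_Q^{q/2}+[B^2]_Q^{q/2}.
\end{equation}
Put $\D_s^v(Q)=\E\En_v(a)-\En_v(Q)\ge0$. The next lemma replaces exact telescoping.

\begin{lemma}\label{flux}
We have $\int\D_s^v\,d\mu\lesssim s^2N_0$, where $N_0=\|A\|_q^q+\|B\|_q^q$.
\end{lemma}

\begin{proof}
On $\Gamma$ we have $z=\varphi(x,y)$ and $y=\psi(x,z)$ with Lipschitz functions $\varphi,\psi$. Let $\sigma$ be the image of $dx\,dy$ on the graph of $\varphi$ in $\R^3$. Let $\En_u$ be the function on $\R^3$ that gives the energy $\En_v$ of the cube of side $u$ with a given center.

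\emph{Step 1: telescoping.} Let $t=2^{-s}u$. Let $\iota_u$ be the normalized indicator of $Q(0,u)\subset\R^3$, and let $\nu$ be the uniform measure on the centers of its subcubes of side $t$. Thus $\iota_u=\iota_t*\nu$. Take an even $\eta\in C_c^\infty(\R^3)$ that is nonnegative, has integral $1$ and is positive on a large ball. Subscripts on $\eta$ denote $L^1$-normalized dilates. Integrating out the other coordinates gives
\[ \int\D_s^v\,d\mu\lesssim\sum_u\int(\En_t*\nu-\En_u)*\iota_u*\eta_u\,d\sigma. \]
Put $\Theta(u)=\int\En_u*\iota_u*\eta_u\,d\sigma$. By \eqref{size}, $0\le\Theta(u)\lesssim N_0$. The summand equals
\[ \Theta(t)-\Theta(u)+\int\En_t*\iota_t*(\nu*\nu*\eta_u-\eta_t)\,d\sigma. \]
Over any finite interval of scales the first two terms sum to $O(sN_0)$. Furthermore,
\[ \nu*\nu*\eta_u-\eta_t=(\nu*\nu*\eta_u-\eta_u)+\sum_{t\le w<u}(\eta_{2w}-\eta_w), \]
with $w$ dyadic. This is a sum of $O(s)$ terms $w\partial_i\chi$, where $t\le w\le u$, $\chi$ is supported in $Q(0,Cw)$, and $|\partial^\alpha\chi|\lesssim w^{-3-|\alpha|}$.

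For a smooth function $G$ whose restriction to the graph has compact support, the chain rule gives
\[ \int\partial_xG\,d\sigma=-\int\varphi_x\,\partial_zG\,d\sigma,\qquad
\int\partial_yG\,d\sigma=-\int\varphi_y\,\partial_zG\,d\sigma. \]
Also, $\En_t*\iota_t$ is the expectation of the step function $\En_t^\omega$ whose value at a point is the energy of the random dyadic cube of side $t$ containing it. We change variables from $y$ to $z$. It remains to prove, for a fixed ratio $w/t\le2^s$ and a fixed function $b$ with $|b|\lesssim1$, that
\begin{equation}\label{goal}
\sum_t\E_\omega\Big|\iint b(x,z)\,(w\partial_z\chi*\En_t^\omega)(x,\psi(x,z),z)\,dx\,dz\Big|\lesssim sN_0.
\end{equation}

\emph{Step 2: energies of one function.} Let $I,J,J'$ be the dyadic intervals of length $t$ containing $x,y,y'$. Let $\Delta_A(x,y,y')$ be the value of $\Delta$ at the two operators $AA^*$ that belong to $I\times J$ and $I\times J'$. For $L\ge t$ and a large constant $C$ put
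\[ \mathcal G_A(t)=\frac1L\iiint_{|y-y'|\le CL}\Delta_A(x,y,y')\,dx\,dy\,dy', \]
and define $\mathcal G_B(t)$ in the same way. We claim that, when $L/t$ is fixed,
\begin{equation}\label{single}
\sum_t\E_\omega\big(\mathcal G_A(t)+\mathcal G_B(t)\big)\lesssim N_0\log(2L/t).
\end{equation}
Take a power of two $L'\sim L$ with $L'\ge4CL$, and consider the intervals $\widehat J$ of length $L'$ that are unions of dyadic intervals of length $t$. Each relevant pair $J,J'$ lies in at least $L'/(4t)$ of them. Write $\mathcal A(I,J)$ for $f(AA^*)$ on $I\times J$. By convexity, the average of $\Delta_A$ over $J,J'\subset\widehat J$ is at most $\E_{J\subset\widehat J}\mathcal A(I,J)-\mathcal A(I,\widehat J)$.

Let $\alpha(t_1,t_2)$ be the integral of $\mathcal A$ over all translates of a $t_1\times t_2$ rectangle. It lies between $0$ and $N_0$, and it decreases in each dyadic argument. Hence
\[ \E_\omega\mathcal G_A(t)\lesssim\alpha(t,t)-\alpha(t,L')\le\alpha(t,t)-\alpha(L',L'), \]
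and \eqref{single} follows by telescoping.

\emph{Step 3: splitting the derivative.} Choose an even $\theta\in C_c^\infty(\R)$ with integral zero for which Calder\'on's reproducing formula holds. With $*_z$ denoting convolution in $z$,
\[ w\partial_z\chi=\int_0^\infty\theta_l*_z\zeta_l\,\frac{dl}l,\qquad\zeta_l=\theta_l*_zw\partial_z\chi. \]
Fix the ratio $\lambda=l/w$, and put $L=\max(w,l)$ and $\varepsilon=\min(\lambda,\lambda^{-1})$. The function $\zeta_l$ has integral zero in $z$, is $O(\varepsilon w^{-2}L^{-1})$, and is supported where $|x|,|y|\lesssim w$ and $|z|\lesssim L$. With $G=\zeta_l*\En_t^\omega$, we must estimate
\[ \iiint b(x,z')\theta_l(z'-z)\,G(x,\psi(x,z'),z)\,dx\,dz\,dz'=\mathcal J'_t+\mathcal J''_t, \]
where $\mathcal J'_t$ is the same integral with $\psi(x,z)$ in place of $\psi(x,z')$.

Let $\xi_1,\xi_2$ be uniform on $[-C'w,C'w]$ and let $\xi_2',\xi_3,\xi_3'$ be uniform on $[-C'L,C'L]$, all independent. The cancellation of $\zeta_l$ shows that $G(x,y,z)$ is an average of
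\[ \En_t^\omega(x-\xi_1,y-\xi_2,z-\xi_3)-\En_t^\omega(x-\xi_1,y-\xi_2,z-\xi_3') \]
against a function of $(\xi_1,\xi_2,\xi_3)$ of size $O(\varepsilon)$.

Thus $\mathcal J''_t$ is an integral of mixed differences in the second and third variables. Insert the intermediate point $\psi(x,z)-\xi_2'$ in the second variable and apply \eqref{mixed}. Each of
\[ (x-\xi_1,\psi(x,z')-\xi_2),\qquad(x-\xi_1,\psi(x,z)-\xi_2),\qquad(x-\xi_1,z-\xi_3) \]
has bounded density in the plane. In each case the comparison point is within distance $O(L)$ and has conditional density $O(1/L)$. It follows that
\[ |\mathcal J''_t|\lesssim\varepsilon\big(\mathcal G_A(t)+\mathcal G_B(t)\big). \]
In $\mathcal J'_t$ we integrate in $z'$ and apply \eqref{grad}. This gives $|\mathcal J'_t|\lesssim\varepsilon(\mathcal G_B(t)+\mathcal C(t))$, where
\[ \mathcal C(t)=\iint|\theta_l*_zb|^2(x,z)\,\E_\xi\En_t^\omega(x-\xi_1,\psi(x,z)-\xi_2,z-\xi_3)\,dx\,dz. \]

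\emph{Step 4: the Carleson measure.} By \eqref{size},
\[ \mathcal C(t)\lesssim\sum_{\ell(R)=t}|R|\big(c_R[A^2]_R^{q/2}+c'_R[B^2]_R^{q/2}\big). \]
Here $R$ runs over dyadic squares, and $c_R|R|$ is the integral of $|\theta_l*_zb|^2$ times the probability that $(x-\xi_1,\psi(x,z)-\xi_2)\in R$. The number $c_R'$ is defined similarly with $(x-\xi_1,z-\xi_3)$. The density bounds above give $c_R,c_R'\lesssim1$.

Fix a dyadic square $R_0$. In the sum $\sum_{R\subseteq R_0}c_R|R|$, the scales with $L\le\ell(R_0)$ involve $b$ only on a square of side $O(\ell(R_0))$. By Plancherel's theorem they contribute $O(|R_0|)$. There are $O(\log(2L/t))$ other scales, and each contributes $O(|R_0|)$. The same holds for $c_R'$. Since $q/2>1$, the dyadic Carleson embedding theorem gives $\sum_t\mathcal C(t)\lesssim N_0\log(2L/t)$.

Together with \eqref{single}, this bounds the left side of \eqref{goal} by
\[ CN_0\int_0^\infty\min(\lambda,\lambda^{-1})(s+|\log\lambda|)\,\frac{d\lambda}\lambda\lesssim sN_0.\qedhere \]
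\end{proof}

\begin{proof}[Proof of Proposition \ref{local} for type \textup{(II)}]
Define $\D_s^e$ like $\D_s^v$, but with the energy $\|F_e\|_{S^q}^q$, and let $\D_s=\sum_v\D_s^v+\sum_e\D_s^e$. Lemma \ref{flux}, applied also with $B=0$, gives \eqref{total}.

Let $Q$ be good. Give each vertex either the interval $I_v$ or the disjoint union $a_v\sqcup a_v'$, with normalized measure. In the second case let $D_v$ be multiplication by $1$ on $a_v$ and by $-1$ on $a_v'$, and let $\Delta_v=\Delta(A,B;D_v)$. By separate convexity, the expected energy of any such random box lies between $\En_v(Q)$ and $\E\En_v(a)$. This remains true if $a_v\sqcup a_v'$ is replaced by $a_v$. Thus
\begin{equation}\label{gap}
\E\Delta_v\le\D_s(Q).
\end{equation}

Let $\alpha_e$ be the $S^q$ norm of $F_e$ on the random box, and let $\alpha_0\lesssim1$ be its $S^q$ norm on $Q$. The square of this norm is separately convex too, so $\alpha_0^2\le\E\alpha_e^2\le[F_e^2]_Q\lesssim1$. The expression
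\[ \alpha_e^q-\alpha_0^q-\tfrac q2\alpha_0^{q-2}(\alpha_e^2-\alpha_0^2) \]
is nonnegative and has expectation at most $\D_s^e(Q)$. It exceeds $\alpha_e^2$ when $\alpha_e$ is larger than a suitable constant $C\ge1$. With $\alpha_e'=\alpha_e\one_{\alpha_e>C}$ we therefore have
\begin{equation}\label{large}
\E(\alpha_e')^2\le\D_s(Q).
\end{equation}

First subdivide only at $v$, and let $e,e'$ be the edges at $v$. By \eqref{two} and H\"older's inequality for Schatten norms,
\[ [G_v^2]_Q^{1/2}=2\|A^*D_vB\|_{S^2}\lesssim\Delta_v^{1/2}+\alpha_e'\alpha_{e'}+\alpha_e\alpha'_{e'}. \]
So $\E[G_v^2]_Q^{1/2}\lesssim\D_s(Q)^{1/2}$. Now \eqref{finner} with $d=2$ gives \eqref{first}. It also gives (ii), with $\mathcal L=(e'',e'')$, where $e''$ is the other edge at the vertex of $e\setminus v$. If the cycle has length at least four, then a minimal non-face is a nonadjacent pair, and (i) follows in the same way.

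For the triangle, the only non-face consists of all three vertices, and we subdivide at all of them. The mixed difference is $8$ times the trace in \eqref{three}. This trace is at most $\alpha_1\alpha_2\alpha_3$ in absolute value, because $q\le3$. We distinguish whether none, one, or more than one of these norms exceeds $C$, and obtain
\[ |\square^ZP|\lesssim\sum_v\Delta_v+\sum_i\alpha_i'+\sum_i\alpha_i'\alpha_{i+1}'\alpha_{i+2}. \]
By \eqref{gap}, \eqref{large} and \eqref{finner}, the expectation of the right side is $O(\D_s(Q))$.
\end{proof}

\section{Decomposition into entangled paraproducts}\label{sec4}

In this section we assume (a) of Theorem \ref{main}. For each face $U$ choose an edge $e(U)\supseteq U$. For a random dyadic cube $R\subset\R^e$, let $Q(R)\subset\R^V$ be the dyadic cube of the same generation that contains the point of $\Gamma$ above the center of $R$. It is admissible, and $Q(R)_e=R$.

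A \emph{chain} is a sequence $\ch=((Z_1,k_1),\dots,(Z_l,k_l))$ in which $k_1>\dots>k_l$, the sets $Z_i\subseteq V$ are nonempty and disjoint, and $Z_1\cup\dots\cup Z_{l-1}$ is a face. In particular, $l\le r+1$. The \emph{pattern} of $\ch$ is $(Z_1,\dots,Z_l)$. We write $U(\ch)=Z_1\cup\dots\cup Z_l$ and $k(\ch)=k_l$.

We define kernels $K_\ch$ recursively, starting with $K_{(Z,k)}=\mathsf D_k^Z\mathsf E_k^{Z^c}K$. Put $b_\ch^e=\int K_\ch\,dx_{e^c}$ for every edge $e\supseteq U(\ch)$. If $U=U(\ch)$ is a face and $e=e(U)$, define the \emph{paraproduct kernel}
\[ \pi_\ch(x)=2^{k(\ch)(n-r)}\,b_\ch^e(x_e)\sum_{\ell(R)=2^{-k(\ch)}}\one_{Q(R)}(x), \]
and, for $k<k(\ch)$ and $\emptyset\ne Z\subseteq U^c$,
\begin{equation}\label{recursion}
K_{\ch,(Z,k)}=\mathsf D_k^Z\mathsf E_k^{(U\cup Z)^c}(K_\ch-\pi_\ch).
\end{equation}
By induction, $K_\ch$ and $\pi_\ch$ lie in the range of $\mathsf D_{k_1}^{Z_1}\cdots\mathsf D_{k_l}^{Z_l}\mathsf E_{k_l}^{U^c}$. The purpose of the subtraction is that $K_\ch-\pi_\ch$ has integral zero in $x_{e^c}$. Let
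\[ \Phi_k(x)=2^{k(n-r)}(1+2^k\rho(x))^{r-n-\delta}. \]

\begin{lemma}\label{decay}
We have $|K_\ch|\lesssim\Phi_{k_l}$ and, when $\pi_\ch$ is defined, $|\pi_\ch|\lesssim\Phi_{k_l}$. If $\E'$ denotes expectation conditioned on the lattices of generation $k_1+1$, then
\[ \E'|K_\ch|\lesssim2^{-\delta(k_1-k_l)/r}\,\Phi_{k_l}. \]
\end{lemma}

\begin{proof}
For $l=1$, use the first condition in (a) near $\Gamma$ and \eqref{CZ} elsewhere. In the recursion we have $|\pi_\ch|\lesssim\Phi_{k(\ch)}\int|K_\ch|\,dx_{e^c}$. The operator in \eqref{recursion} is dominated by the centered average of radius $2^{-k}$ in the variables $U^c\supseteq e^c$. These two positive operators do not depend on the grids. They map $\Phi_{k(\ch)}$ to $O(\Phi_{k(\ch)})$ and $O(\Phi_k)$, respectively. This proves the pointwise bounds. It also shows that a gain in $\E'|K_\ch|$ is inherited by every extension of $\ch$.

We now obtain a gain from one step. Let $j=k(\ch)$ and $g=K_\ch-\pi_\ch$. Let $t(x_e)$ be the distance from $\gamma_e(x_e)$ to the boundary of the cube of generation $k+1$ in $\R^{e^c}$ that contains it. Then
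\[ |\mathsf E_{k+1}^{e^c}g|\lesssim(1+2^jt(x_e))^{-\delta}\,\Phi_k. \]
On the other cubes this follows by integrating $|g|\lesssim\Phi_j$. On the cube containing $\gamma_e(x_e)$ we first replace the integral by minus the integral over the complement.

For $\tau\ge2^{-j}$, the conditional probability of $t(x_e)\le\tau$ is $O(2^k\tau)$. Thus $\E'(1+2^jt(x_e))^{-\delta}\lesssim2^{-\delta(j-k)}$. We may insert $\mathsf E_{k+1}^{e^c}$ before $g$ in \eqref{recursion}, so this step gains the factor $2^{-\delta(j-k)}$. Finally, use the step with the largest gap, which is at least $(k_1-k_l)/r$.
\end{proof}

Expanding $K_\ch-\pi_\ch$ into martingale differences in the variables $U^c$ gives the sum of the kernels \eqref{recursion}. Moreover, $\mathsf E_k^VK$ tends to $0$ uniformly as $k\to-\infty$, and to $K$ boundedly almost everywhere as $k\to\infty$. Hence, for every choice of grids,
\begin{equation}\label{expansion}
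\Lambda(\mathbf F)=\lim_{N\to\infty}\bigg(\sum_{\substack{|k_1|\le N\\U(\ch)\text{ non-face}}}\int K_\ch P
+\sum_{\substack{|k_1|\le N\\U(\ch)\text{ face}}}\int\pi_\ch P\bigg).
\end{equation}
For fixed $N$ the sums converge absolutely, since $\Phi_k\le2^{k(n-r)}$. We begin with the cancellative terms.

\begin{proposition}\label{canc}
With $Z$ running over the minimal non-faces,
\[ \E\sum_{U(\ch)\text{ non-face}}\Big|\int K_\ch P\Big|\lesssim\sum_Z\sum_{s\ge1}2^{-\delta s/(2r)}\int\osc_s^Z\,d\mu. \]
\end{proposition}

\begin{proof}
Fix $\ch$ and a minimal non-face $Z\subseteq U(\ch)$. Put $t=2^{-k_1-1}$, $u=2^{-k_l}$ and $g=k_1-k_l$. Let $a(x)$ be the dyadic cube of side $t$ containing $x$. The kernel $K_\ch$ is constant on these cubes. In each variable of $Z$ it has mean zero on every dyadic interval of length $u$. So for any dyadic cube $Q_0$ of side $u$ and any cube $a'$ of side $t$,
\begin{equation}\label{insert}
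\int_{Q_0}K_\ch P=\int_{Q_0}K_\ch(x)\,\square^ZP(a(x),a')\,dx.
\end{equation}

For $j\ge0$ let $u_j=2^{j+1}u$, and let $\mathcal Q_j$ be the family of admissible cubes of side $u_j$ that are unions of dyadic cubes of side $t$. Define
\[ \Psi_j(x)=(t/u_j)^n\sum_{Q\in\mathcal Q_j}\one_Q(x)\,\E_{a'\subset Q}|\square^ZP(a(x),a')|. \]
This function depends only on the lattices of generation $k_1+1$, and
\[ \E\int\Psi_j=\int_{\rho(x)\le u_j}\osc_{g+j+2}^Z(Q(x,u_j))\,dx. \]

Given $Q_0$, take the least $j\ge0$ with $\dist(Q_0,\Gamma)\le2^ju$. At least $(u_j/2t)^n$ cubes of $\mathcal Q_j$ contain $Q_0$. Averaging \eqref{insert} over these cubes and over $a'$ in them gives
\[ \Big|\int K_\ch P\Big|\lesssim\sum_{j\ge0}\int_{\Sigma_j}|K_\ch|\Psi_j, \]
where $\Sigma_0=\R^V$ and $\Sigma_j=\{\rho>2^{j-1}u\}$ for $j\ge1$. On $\Sigma_j$, Lemma \ref{decay} gives $\E'|K_\ch|\lesssim2^{-\delta g/r-\delta j}u_j^{r-n}$. There are $O((1+g)^r)$ chains with given $k_1$ and $g$. Summing over $k_1$, and then over $g$ and $j$, completes the proof.
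\end{proof}

For the paraproducts, fix $N$ and a pattern whose union $U$ is a face. Let $e=e(U)$ and
\[ \beta_k=\sum_{|k_1|\le N,\ k(\ch)=k}b_\ch^e, \]
where the sum is over chains with this pattern. Choose $v\in Z_l$. On a dyadic cube $R\subset\R^e$ of generation $k$ we have $\beta_k=\beta_Rh_v$, with $\beta_R$ a function of $x_{e\setminus v}$. The contribution of the pattern to \eqref{expansion} is
\begin{equation}\label{para}
\sum_R|R|\,[\beta_Rh_vP]_{Q(R)}.
\end{equation}

\begin{lemma}\label{symbol}
For $1<p<\infty$ and every cube $R_0\subset\R^e$ of side $O(2^{-k_0})$,
\[ \Big\|\Big(\sum_{k\ge k_0}|\beta_k|^2\Big)^{1/2}\Big\|_{L^p(R_0)}\lesssim2^{-k_0r/p}. \]
\end{lemma}

\begin{proof}
By covering, we may assume that $R_0$ is dyadic of generation $k_0$. We first show, for every pattern and every edge $e$ containing its union, that
\begin{equation}\label{induction}
\Big\|\Big(\sum_{k(\ch)\ge k_0}|b_\ch^e|^2\Big)^{1/2}\Big\|_{L^p(R_0)}\lesssim2^{-k_0r/p}.
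\end{equation}
For chains of length one, $b_{(Z,k)}^e=\mathsf D_k^Z\mathsf E_k^{e\setminus Z}T_e(\one)$. So \eqref{induction} follows from the John--Nirenberg inequality and the dyadic square function estimate.

For the inductive step, let $U=U(\ch)$ and $U\cup Z\subseteq e$. By \eqref{recursion},
\[ b^e_{\ch,(Z,k)}=\mathsf D_k^Z\mathsf E_k^{e\setminus(U\cup Z)}\Big(b_\ch^e-\int\pi_\ch\,dx_{e^c}\Big). \]
The $\ell^2$-valued square function estimate in the variables $e\setminus U$ removes the sum over $k$. The terms $b_\ch^e$ are covered by the inductive hypothesis. Since $\pi_\ch$ is supported within $2^{-k(\ch)}$ of $\Gamma$, almost everywhere on $R_0$ we have
\[ \Big|\int\pi_\ch\,dx_{e^c}\Big|\lesssim M_*\big(b_\ch^{e(U)}\one_{R'}\big)\circ\tau_{e,e(U)}, \]
where $R'$ is a fixed cube of side $O(2^{-k_0})$. The vector-valued maximal inequality and the inductive hypothesis for $e(U)$ now prove \eqref{induction}.

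Finally, $b_\ch^e$ is a martingale difference of generation $k_i\ge k_0$ in each variable of $Z_i$. Apply the reverse $\ell^2$-valued square function inequality on $R_0$, successively in one variable from each of $Z_1,\dots,Z_{l-1}$. This bounds the norm in the lemma by the left side of \eqref{induction}.
\end{proof}

\begin{proposition}\label{noncanc}
In the setting of Section \ref{sec3}, uniformly in $N$,
\[ \E\sum_{Q(R)\text{ good}}|R|\,|[\beta_Rh_vP]_{Q(R)}|\lesssim\ell(Q^*)^r. \]
\end{proposition}

\begin{proof}
We may restrict the sum to the finite family $\mathcal R$ of cubes with $Q(R)$ good and $\ell(R)\ge2^{-N}$. By \eqref{total},
\[ \E\sum_R|R|\D_1(Q(R))\le\int\D_1\,d\mu\lesssim\ell(Q^*)^r. \]
In view of Proposition \ref{local}(ii) and the Cauchy--Schwarz inequality, it suffices to show that $\sum_{R\in\mathcal R}\int_R|\beta_R|^2w_{Q(R)}\lesssim\ell(Q^*)^r$. Write $d=d_e$ and $q=q_e$. By H\"older's inequality and Lemma \ref{symbol}, this follows from
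\begin{equation}\label{maximal}
\int\Big(\sup_{R\in\mathcal R}w_{Q(R)}\one_R\Big)^{q/d}\lesssim\ell(Q^*)^r.
\end{equation}

Add to $\mathcal R$ all ancestors of side at most $\ell(Q^*)$. Call a cube a \emph{leaf} if it is not in the enlarged family but its parent is. The leaves are disjoint, they cover the cubes of $\mathcal R$, and their total measure is $O(\ell(Q^*)^r)$. For a leaf $L$, a fixed dilate of $Q(L)$ contains a good cube, so $[\widetilde F_{e'}^q]_{Q(L)}\lesssim1$ for $e'\in\mathcal L$.

If $R\supseteq L$, then $Q(L)$ lies in a fixed dilate of $Q(R)$. Hence $w_{Q(R)}\lesssim\widetilde w_{Q(L)}$ almost everywhere on $L$, where $\widetilde w$ is defined with $\widetilde F_{e'}$ in place of $F_{e'}$. By \eqref{finner} and Jensen's inequality,
\[ [\widetilde w_{Q(L)}^{\,q/d}]_L\le\prod_{e'\in\mathcal L}[\widetilde F_{e'}^q]_{Q(L)}^{1/d}\lesssim1. \]
Summing over the leaves proves \eqref{maximal}.
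\end{proof}

\section{Proof of the T(1) theorem}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
(a) $\Rightarrow$ (e) After decreasing the exponents, we may assume that they are as in Section \ref{sec3}. We construct $\mathcal S$ from the functions $|F_e|$. It then works simultaneously for the positive and negative parts of their real and imaginary parts, so we may suppose that $F_e\ge0$.

Let $\ell_0\in2^{\mathbb Z}$ exceed the diameter of the support of $F_{e_0}$. Start with the standard dyadic cubes $S\subset\R^{e_0}$ of side at least $\ell_0$ for which $S^*_{e_0}$ meets this support. There are $O(1)$ of them at each scale. For each selected $S$ put
\[ \lambda_e(S)=[F_e^{q_e}]_{S_e^*}^{1/q_e},\qquad F_e^S=F_e\one_{S_e^*}/\lambda_e(S). \]
If some $\lambda_e(S)$ is zero, then $P$ vanishes on $S^*$ and nothing more needs to be done for $S$. Otherwise the maximal inequalities show that
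\[ \Omega_S=\bigcup_e\big\{M\big((\widetilde F_e^S)^{q_e}\big)\circ\tau_{e_0,e}>C\big\} \]
has measure at most $|S|/2$ if $C$ is large. When $\ell(S)\le\ell_0$, select the maximal dyadic subcubes of $S$ contained in $\Omega_S$, and iterate. The resulting family satisfies $\sum_{S'\in\mathcal S,\,S'\subseteq S}|S'|\lesssim|S|$ for every dyadic cube $S$. This packing condition is equivalent to sparseness \cite{LN19}.

For an admissible cube $Q=Q(x,u)$, let $S(Q)$ be the standard dyadic cube of side $u$ containing $x_{e_0}$. If $C_0$ is large, then $Q\subseteq S^*$ whenever $S\supseteq S(Q)$. If $P$ does not vanish on $Q$, assign $Q$ to the smallest $S\in\mathcal S$ containing $S(Q)$. Then $S(Q)$ contains a point outside $\Omega_S$, and the point of $\Gamma$ above it is within $O(u)$ of $Q$. So $Q$ is good for the functions $F_e^S$ and the cube $Q^*=S^*$.

By Proposition \ref{local} and homogeneity,
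\[ \int\osc_s^Z\,d\mu\lesssim s^2\sum_{S\in\mathcal S}|S|\prod_e\lambda_e(S) \]
for every minimal non-face $Z$. Proposition \ref{canc} then bounds the expected absolute value of the first sum in \eqref{expansion} by the sparse form. Proposition \ref{noncanc} does the same for each of the finitely many sums \eqref{para}. The family $\mathcal S$ depends neither on the random grids nor on $N$, so Fatou's lemma gives (e).

(e) $\Rightarrow$ (c) Choose $d_e<q_e<p_e$. Using the sets $E_S$, we bound the sparse form by
\[ C\int_{\R^{e_0}}\prod_e(M|F_e|^{q_e})^{1/q_e}\circ\tau_{e_0,e}\lesssim\prod_e\|F_e\|_{p_e}. \]

(c) $\Rightarrow$ (d) The range of exponents is nonempty because $\sum1/d_e>1$.

(d) $\Rightarrow$ (b) Take $F_{e'}=\one_{Q_{e'}}$ for $e'\ne e$, and take the supremum over $|F_e|\le\one_{Q_e}$.

(b) $\Rightarrow$ (a) The first condition is immediate. Let $R\subset\R^e$ be a cube with center $c$, and let $Q$ be the cube of side $C\ell(R)$ centered at $(c,\gamma_e(c))$, with $C$ large. By \eqref{CZ}, for $x_e\in R$,
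\[ \int_{\R^{e^c}\setminus Q_{e^c}}|K(x_e,x_{e^c})-K(c,x_{e^c})|\,dx_{e^c}\lesssim1. \]
So on $R$ the function $T_e(\one)$ differs from $\int_{Q_{e^c}}K\,dx_{e^c}$ by a constant and a function of size $O(1)$. By (b), its mean oscillation on $R$ is $O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The graph of $\varphi$ is a singular surface for the triangle, and a constant multiple of $K(x,y,z)=k(z,\varphi(x,y))$ satisfies \eqref{CZ}. We check (b) on a cube $I_1\times I_2\times I_3$ of side $\ell$. Let $T$ be the operator with kernel $k$, let $T^t$ be its transpose, and let $\psi(x,\cdot)$ be the inverse of $\varphi(x,\cdot)$. Then
\[ \int_{I_3}K\,dz=(T^t\one_{I_3})(\varphi(x,y)),\qquad
\int_{I_2}K\,dy=T\big(\one_{\varphi(x,I_2)}|\partial_2\psi(x,\cdot)|\big)(z). \]
For fixed $x$, each of these functions has $L^2$ norm $O(\ell^{1/2})$ in the remaining variable. The Cauchy--Schwarz inequality gives (b) for two of the edges. The third follows by exchanging $x$ and $y$.
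\end{proof}

\end{document}
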